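# Generic regularity of isoperimetric regions up to dimension eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of dimension at most 11, we prove that for an open and dense set of smooth metrics the isoperimetric region of a prescribed volume fraction is unique (up to complement at half volume), smooth and strictly stable. Generic smoothness was previously known only up to dimension 8. In dimension $n+1\ge 12$, the singular set is generically $\mathcal H^{n-10}$-null, three dimensions better than the sharp bound for arbitrary metrics. In every dimension, the sharp quadratic quantitative isoperimetric inequality holds for a dense set of metrics.

## 1. Introduction

Let $M^{n+1}$ be a closed connected manifold, $n\geq1$. Give the space $\operatorname{Met}(M)$ of smooth metrics the $C^\infty$ topology. We write $P$ for perimeter and $|\cdot|$ for volume. For $s\in(0,1)$, let $\mathcal I_s(g)$ be the family of sets of least perimeter among sets of volume $s|M|$. We call the minimizer *unique* if $\mathcal I_s(g)=\{E\}$, or if $s=\frac12$ and $\mathcal I_s(g)=\{E,E^c\}$.

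An isoperimetric boundary is a smooth hypersurface of constant mean curvature outside a closed singular set of dimension at most $n-7$ [Mag, Mor]. This bound is sharp [MN1], and singularities also occur with nonzero mean curvature [MN2]. We ask whether they disappear for a generic metric.

A related question is whether the sharp quantitative isoperimetric inequality holds, that is, whether there is $c>0$ such that
$$
P(F)-P(E)\ \ge\ c\min_{E'\in\mathcal I_s(g)}|F\triangle E'|^2
\qquad\text{for } E\in \mathcal I_s(g)\text{ and all }F\text{ with }|F|=s|M|. \tag{Q}
$$

### Previous results

* Chodosh, Engelstein and Spolaor [CES] showed that (Q) can fail, and that it holds generically when $n+1\le7$.
* Marshall-Stevens, Niu and Parise [MNP] proved generic smoothness, nondegeneracy and (Q) when $n+1=8$, where singularities are isolated.
* Niu [N1] proved generic uniqueness in all dimensions. That paper records generic regularity and nondegeneracy above dimension 8 as open. Niu also proved a quadratic inequality for all Euclidean minimizing cones [N2].
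* For area minimization *without* a volume constraint, generic smoothness is due to Hardt–Simon and Smale in dimension 8 [HS, Sm], to Chodosh–Mantoulidis–Schulze in dimensions 9 and 10 [CMS1, CMS2], and to Chodosh–Mantoulidis–Schulze–Wang in dimension 11 [CMSW]. In higher dimensions it is open, and [CMSW] gives the bound $\dim\operatorname{sing}\le n-10-\epsilon_n$.

### New results

Fix $s\in(0,1)$. A smooth boundary is *strictly stable* if its second variation is positive on nonzero functions of mean zero.

**Theorem 1.** *Let $n+1\le 11$. For an open and dense set of $g\in\operatorname{Met}(M)$, the minimizer in $\mathcal I_s(g)$ is unique, its boundary is smooth and strictly stable, and (Q) holds.*

**Theorem 2.** *Let $n+1\ge12$. For a residual set of $g\in \operatorname{Met}(M)$, the minimizer $E\in\mathcal I_s(g)$ is unique and $\mathcal H^{n-10}(\operatorname{sing}\partial E)=0$.*

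**Theorem 3.** *In every dimension, there is a dense set of $g\in \operatorname{Met}(M)$ for which the minimizer is unique and (Q) holds.*

**Corollary 4.** *Let $n+1\le11$. The conclusions of Theorem 1 hold:*

1. *at each fixed volume $m>0$, for an open dense subset of the metrics with $|M|>m$;*
2. *for an open dense set of metric–volume pairs;*
3. *for an open dense set of volumes, for each metric in a residual set.*

Thus generic smoothness holds for the isoperimetric problem in every dimension in which it is known for the Plateau problem. For $n+1\ge12$ we do not prove generic smoothness, and Theorem 3 asserts density only.

### Method

The unconstrained results rest on a comparison principle: minimizers with ordered data are nested. The volume constraint destroys this principle. We recover it near the singular set.

In §3 we show that the volume between two nested boundaries cannot concentrate on the singular set. In §4 we deduce that, near its singular set, an isoperimetric region minimizes $P-H|\cdot|$ with *no* constraint and with a quadratic gain. No assumption on tangent cones is needed.

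In §5 we prove a Sard theorem for nested families of constant mean curvature. In §6 we construct a finite-dimensional family of metrics and coordinates on its set of minimizers. The metric is a Lipschitz function of these coordinates, and minimizers along lines in one fixed direction are nested near the singular set. Fubini's theorem then gives generic regularity. Section 7 treats (Q).

The strategy of §5 comes from [CMS1, CMS2, CMSW]; see also [FRS]. It balances cone splitting against the growth of positive Jacobi fields, and it uses a cubic term at quadratic cylinders. Those papers treat zero mean curvature, so we give a full proof. Our barrier argument follows Simon [Si2] and Székelyhidi [Sz], with an explicit function of the kind used in [DM, Liu]. The penalization arguments are versions of the selection principle [CL, AFM].

## 2. Preliminaries

Put
$$d=\max\{n-10,0\},\qquad \mathcal A_H(F)=P(F)-H|F|.$$
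The $\lambda$-neighborhood of a set $Z$ is $N_\lambda(Z)$, and $\omega_n$ is the volume of the unit $n$-ball. On the regular part of a boundary with outer normal $\nu$, set
$$L=\Delta+|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu),\qquad \mathcal Q(u,v)=\int \nabla u\cdot\nabla v-\big(|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)\big)uv .$$
We pass to subsequences without relabeling. We use the following known facts.

**(P1) Almost minimizers** [Mag, Part III]. A set $E$ is a *$\Lambda$-minimizer* in an open set $U$ if $P(E;U)\le P(F;U)+\Lambda|E\triangle F|$ whenever $E\triangle F\Subset U$. We take the open representative whose boundary is the support of its perimeter measure.

Such sets satisfy uniform volume and area density bounds and the almost monotonicity formula. Their singular sets have dimension at most $n-7$. A boundary point touched from one side by a smooth hypersurface is regular.

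For smoothly converging metrics, $\Lambda$-minimizers subconverge in $L^1_{\rm loc}$. Their boundaries converge as measures and locally in Hausdorff distance. Near regular points of the limit they converge as single $C^{1,\alpha}$ graphs. In particular, the Hausdorff content $\mathcal H^d_\infty$ of the singular set, in a fixed reference metric on $M$, is upper semicontinuous. Blow-up limits minimize perimeter in $\mathbb R^{n+1}$.

**(P2) Isoperimetric regions.** These are compact under convergence of $(g,s)$ [N1, Appendix A]. The isoperimetric profile is locally Lipschitz, locally uniformly in $g$ [BP, Rit]. Hence, with $\Lambda$ locally uniform in $(g,s)$,
$$P(E)\le P(F)+\Lambda\big||F|-|E|\big|\qquad\text{for }E\in\mathcal I_s(g)\text{ and all }F. \tag{2.1}$$

**(P3) Graphs.** Let $\Sigma=\partial E$ have constant mean curvature $H$. Over a compact part of $\operatorname{reg}\Sigma$, the functional $\mathcal A_H$ of a normal graph $\psi$ has the form $\int\mathcal L[\psi]$, where $\mathcal L[\psi]=\mathcal L(x,\psi,\nabla\psi)$ is smooth. At $(\psi,\nabla\psi)=0$, its first derivative vanishes and its Hessian is the integrand of $\mathcal Q$.

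Suppose two sequences of $\Lambda$-minimizers for metrics $g_j\to g$ converge to $E$, and their mean curvatures are within $\sigma_j$ of constants $H_j\to H$. Subtracting the equations shows that the difference $w_j$ of the graph functions satisfies $L_jw_j=O(\sigma_j)$. Here $L_j$ is a linear divergence-form operator whose coefficients converge in $C^{0,\alpha}_{\rm loc}$ to those of $L$. Interior estimates therefore apply, and so does Harnack's inequality if $w_j\ge0$.

For a cutoff $\zeta$, define the *splicing error*
$$\mathcal R_\zeta(\psi,w)=\int\mathcal L[\psi+\zeta w]+\mathcal L[\psi+(1-\zeta)w]-\mathcal L[\psi]-\mathcal L[\psi+w].$$
With the Hessian acting on the pairs (function, gradient),
$$\mathcal R_\zeta(\psi,w)=-\int\!\int_0^1\!\!\int_0^1 D^2\mathcal L[\psi+a\zeta w+b(1-\zeta)w]\big(\zeta w,(1-\zeta)w\big)\,da\,db. \tag{2.2}$$

**(P4) Entire minimizers.** Let $E$ minimize perimeter in $\mathbb R^{n+1}$, and let $x\in\partial E$. Then $\operatorname{reg}\partial E$ is connected. There is $C=C(n)$ such that every nonnegative superharmonic function $u$ on $\operatorname{reg}\partial E\cap B_{CR}(x)$ satisfies
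$$\int_{\partial E\cap B_R(x)}u\le CR^n\inf_{\operatorname{reg}\partial E\cap B_R(x)}u.$$
See [BG], and also [Si1, W]. By adding a quadratic function, it follows that any $u\geq0$ with $\Delta u$ bounded above is locally integrable across the singular set. Two nested entire minimizers whose boundaries meet are equal [Si1].

**(P5) Cones.** Let $\mathbf C\subset\mathbb R^{n+1}$ be a nonflat minimizing hypercone. Its *spine*, the space of translations preserving it, has dimension at most $n-7$. Let $\lambda_1(\mathbf C)$ be the bottom of the Dirichlet spectrum of $-\Delta-|\mathrm{II}|^2$ on the regular part of its link. Then $\lambda_1(\mathbf C)\le-(n-1)$ [Ss, Z].

When $n=7$, the link is smooth and $-\frac{25}4\le\lambda_1\le-6$. Equality $\lambda_1=-6$ holds only for products of spheres [Per]. A minimizing cone of this kind is congruent to
$$\mathbf Q_{p,q}=\{(z',z'')\in\mathbb R^{p+1}\times\mathbb R^{q+1}:q|z'|^2=p|z''|^2\},\qquad (p,q)=(3,3)\text{ or }(2,4),$$
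because $\mathbf Q_{1,5}$ is not minimizing [So]. The two densities, $15\pi/32$ and $40/27$, are different. A *quadratic cylinder* is a cone congruent to $\mathbf Q_{3,3}\times\mathbb R^{n-7}$ or $\mathbf Q_{2,4}\times\mathbb R^{n-7}$.

**(P6) Generic uniqueness** [N1, Theorem 1]. For each $s$, the minimizer is unique for a residual set of metrics.

In §§3–6 we assume $n\ge7$.

## 3. The volume between nested boundaries

Fix $\Lambda$. Call $(E,F)$ a *$\sigma$-pair* in $(U,g)$ if:

* $E\subset F$ are $\Lambda$-minimizers in $U$;
* $\operatorname{reg}\partial E$ has constant mean curvature $H$;
* the weak mean curvature of $\operatorname{reg}\partial F$ lies in $[H-\sigma,H+\sigma]$.

Note that $|H|\le\Lambda$. Write $\mu(Z)=|(F\setminus E)\cap Z|$.

**Proposition 3.1.** *Let $g_j\to g$ smoothly on $U$ and $0<\delta_j\to0$. Let $(E_j,F_j)$ be $\delta_j$-pairs in $(U,g_j)$, with both sets converging to $E$. Put $\Sigma=\partial E\cap U$. Suppose that the differences of the graph functions satisfy $w_j/\delta_j\to u$ locally uniformly on $\operatorname{reg}\Sigma$, where $u\in L^1_{\rm loc}(\Sigma)$. Then*
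$$\delta_j^{-1}\mu_j\rightharpoonup u\,\mathcal H^n\llcorner\Sigma\quad\text{as Radon measures on }U.$$

*Proof.* Convergence away from $\operatorname{sing}\Sigma$ is clear. We must exclude concentration on $\operatorname{sing}\Sigma$.

Consider a $\sigma$-pair with $\sigma>0$, a point $x\in\partial E$, and a radius small enough that $\mathcal H^n(\partial E\cap B_r(x))\ge\frac34\omega_nr^n$. Define
$$q(x,r)=\inf\Big\{a:\ \mathcal H^n\{y\in\partial E\cap B_r(x):\operatorname{dist}(y,\partial F)\le a\}\ge\tfrac12\omega_nr^n\Big\},$$
$$m(x,r)=r^n\big(q(x,r)+\sigma r^2\big).$$
The quantity $m$ scales like a volume.

*Step 1: a covering estimate.* Consider any sequence as in the statement, consisting of $\sigma_j$-pairs with $0<\sigma_j\le\delta_j$. Let $x_j\in\partial E_j$ converge to $x$. By Chebyshev's inequality, $u\le Cr^{-n}\int_{B_r(x)}u$ on a compact subset of $\operatorname{reg}\Sigma\cap B_r(x)$ of area greater than $\frac12\omega_nr^n$. Hence
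$$\limsup_j \delta_j^{-1}m_j(x_j,r)\le C\int_{\Sigma\cap B_r(x)}(u+1).$$

Given a compact set $Z\subset\operatorname{sing}\Sigma$, choose a maximal $\lambda$-separated set $\{y_i\}\subset Z$ and points $x_{ij}\in\partial E_j$ with $x_{ij}\to y_i$. For large $j$, the balls $B_{2\lambda}(x_{ij})$ cover $N_{\lambda/2}(Z)$. Bounded overlap gives
$$\limsup_j\delta_j^{-1}\sum_i m_j(x_{ij},2\lambda)\le C\int_{\Sigma\cap N_{2\lambda}(Z)}(u+1). \tag{3.1}$$
The right side tends to zero with $\lambda$. So it suffices to prove
$$\mu(B_r(x))\le C\,m(x,r) \tag{3.2}$$
for small $r$, uniformly over pairs, over the metrics $g_j$, and over $x\in\partial E$ in a compact subset of $U$.

*Step 2: one scale.* We claim that there are uniform constants $C,r_0$ with the following property. For $r\le r_0$, there are finitely many balls $B_{r_i}(x_i)$, possibly none, with $x_i\in\partial E\cap B_{2r}(x)$ and $r_i\le r/2$, such that
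$$\mu\Big(B_r(x)\setminus\bigcup_i B_{r_i}(x_i)\Big)\le C\,m(x,r),\qquad\sum_i m(x_i,r_i)\le\tfrac12m(x,r). \tag{3.3}$$

Otherwise take counterexamples with $C=j$ and $r\le1/j$. Rescale them so that $x=0$ and $r=1$. For this new sequence set $\delta_j=m_j(0,1)\ge\sigma_j$. Since the empty family of balls fails, $\delta_j\to0$. The two sets therefore converge to nested entire minimizers whose boundaries meet. By (P4), they have the same limit, with boundary $\Sigma$.

The area of $\partial E_j\cap B_1$ near $\operatorname{sing}\Sigma$ is small. By the definition of $q$, we thus have $w_j\le C\delta_j$ at some point of a fixed compact subset of $\operatorname{reg}\Sigma$. Harnack's inequality and connectedness give $w_j/\delta_j\to u\ge0$ locally uniformly on $\operatorname{reg}\Sigma$, with $|Lu|\le C$. By (P4), $u\in L^1_{\rm loc}(\Sigma)$.

Apply (3.1) with $Z=\operatorname{sing}\Sigma\cap\overline B_1$ and a small fixed $\lambda$. This gives the second inequality in (3.3). Outside the chosen balls the convergence is graphical, so the first inequality holds with a constant independent of $j$. This is a contradiction.

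*Step 3: iteration.* Iterate (3.3), using the constants for a slightly larger compact set. All centers stay in $B_{4r}(x)$. After $i$ steps, the part of $B_r(x)$ outside the remaining balls has $\mu$-measure at most $2Cm(x,r)$. The remaining balls lie within $2^{-i}r$ of $\partial E$, so the volume of their union tends to zero. This proves (3.2). ∎

**Corollary 3.2.** *Fix $(U,g)$, $\Lambda$, and a compact set $K\subset U$.*

*(a) Rescale a sequence of $0$-pairs about points of $K$ at radii tending to zero. Suppose both sets converge to the same entire minimizer, with nonempty boundary $\Sigma$, and $\mu_j(B_2)>0$. Then $\mu_j/\mu_j(B_2)$ subconverges to $u\,\mathcal H^n\llcorner\Sigma$, where $u>0$ and $Lu=0$ on $\operatorname{reg}\Sigma$.*

*(b) There are $C$ and $r_0>0$ such that every $0$-pair satisfies*
$$\mu(B_{2r}(x))\le C\mu(B_r(x))\qquad\text{for } r\le r_0,\ x\in K\cap(\partial E\cup\partial F).$$

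*Proof.* (a) Fix $x_*\in\operatorname{reg}\Sigma$ and let $\delta_j=w_j(x_*)+\mu_j(B_2)$. By Harnack's inequality, $w_j/\delta_j$ subconverges to a Jacobi field $u\ge0$. It is locally integrable by (P4). Proposition 3.1 gives convergence of the measures, and hence $u(x_*)+\int_{B_2}u=1$. Thus $u>0$ by connectedness. Renormalizing proves (a).

(b) Blow up a sequence of counterexamples. If the two limits agree, (a) gives a contradiction. Otherwise their boundaries are disjoint by (P4). One boundary contains the origin, so $\mu_j(B_1)$ is bounded below, again a contradiction. ∎

## 4. Removing the volume constraint near the singular set

**Proposition 4.1.** *Let $E$ be isoperimetric for $g$, and let $S=\operatorname{sing}\partial E$. There is a neighborhood $U_0$ of $S$ with the following property. Suppose $E'$ is isoperimetric for $g'$, with mean curvature $H'$, and $(g',E')$ is sufficiently close to $(g,E)$ in $C^\infty\times L^1$. Then, in the metric $g'$,*
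$$\mathcal A_{H'}(G)-\mathcal A_{H'}(E')\ge|G\triangle E'|^2\qquad\text{whenever }G\triangle E'\subset U_0 .$$

*Proof.* Denote the left side by $\mathcal D(G)$. Submodularity of perimeter gives
$$\mathcal D(G)\ge\mathcal D(G\cup E')+\mathcal D(G\cap E'). \tag{4.1}$$
It therefore suffices to prove the inequality with constant $2$ when $G\supset E'$ or $G\subset E'$. Taking complements reduces the second case to the first.

Suppose that it fails. Then there are $(g_j,E_j)\to(g,E)$ and $G_j\supset E_j$ with
$$G_j\setminus E_j\subset N_j:=N_{1/j}(S),\qquad \delta_j:=|G_j\setminus E_j|>0,\qquad\mathcal D(G_j)<2\delta_j^2 .$$
In particular, $\delta_j\to0$.

Fix a small ball $B$ about a regular point of $\partial E$, with $\overline B\cap S=\emptyset$. Let $\Omega=M\setminus\overline B$. There is $\Lambda_1\geq1$ such that, for large $j$,
$$\mathcal D(G)\ge-\Lambda_1|G\triangle E_j|^2\qquad\text{if }G\triangle E_j\subset\Omega. \tag{4.2}$$
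Indeed, a small volume error $v=|G|-|E_j|$ can be corrected by flowing for time $O(|v|)$ along a fixed vector field supported in $B$. This changes $\mathcal A_{H_j}$ by $O(v^2)$, because $E_j$ is critical. The corrected set has $\mathcal D\ge0$. If $|v|$ is not small, (4.2) follows by increasing $\Lambda_1$.

Put $\Lambda_2=2\Lambda_1+3$. Let $F_j$ minimize
$$J(G)=\mathcal D(G)+2\Lambda_1|G\setminus E_j|^2-\Lambda_2\delta_j|(G\setminus E_j)\cap N_j|$$
among sets with $E_j\subset G\subset E_j\cup\Omega$. Then $J(F_j)\le J(G_j)<-\delta_j^2$. With (4.2), this gives
$$\Lambda_1|F_j\setminus E_j|^2+\delta_j^2\le\Lambda_2\delta_j|(F_j\setminus E_j)\cap N_j|.$$
Consequently,
$$|F_j\setminus E_j|\le\Lambda_2\delta_j,\qquad|(F_j\setminus E_j)\cap N_j|\ge\delta_j/\Lambda_2 . \tag{4.3}$$

Let $G\triangle F_j\Subset\Omega$, and put $a=|G\triangle F_j|$. Comparison with $G\cup E_j$ gives
$$\mathcal D(F_j)\le\mathcal D(G\cup E_j)+C\delta_ja+2\Lambda_1a^2.$$
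Also $|E_j\setminus G|\le a$. Hence (4.1) and (4.2) imply
$$\mathcal A_{H_j}(F_j)\le\mathcal A_{H_j}(G)+C\delta_ja+3\Lambda_1a^2 .$$
So $(E_j,F_j)$ is a $C\delta_j$-pair in $\Omega$, for a uniform $\Lambda$.

By (4.3) and interior estimates, $w_j/\delta_j$ subconverges locally uniformly on $\operatorname{reg}\partial E\cap\Omega$. The limit is integrable by Fatou's lemma. By Proposition 3.1, the limit of $\mu_j/\delta_j$ gives no mass to $S$. This contradicts the second inequality in (4.3). ∎

## 5. A Sard theorem for nested families

**Theorem 5.1.** *Let $U,g,\Lambda,K,r_0$ be as in Corollary 3.2, and let $T\subset\mathbb R$. Let $\{E_t\}_{t\in T}$ be an increasing family of $\Lambda$-minimizers in $U$. Assume that the boundaries $\Sigma_t$ all have the same constant mean curvature, and that $\operatorname{sing}\Sigma_t\subset K$. Suppose that, for some $c>0$,*
$$|(E_t\triangle E_{t'})\cap B_{r_0}(x)|\ge c|t-t'|\qquad\text{for all }t,t'\in T,\ x\in\operatorname{sing}\Sigma_t. \tag{5.1}$$
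*Then $\mathcal H^d(\operatorname{sing}\Sigma_t)=0$ for almost every $t\in T$.*

By Corollary 3.2(b), inequality (5.1) also holds at each smaller radius, with a positive constant depending on that radius.

### 5.1. Positive Jacobi fields on cones

**Lemma 5.2.** *Let $\mathbf C$ be a nonflat minimizing hypercone. There are $\alpha>1$ and $c>0$ such that every positive Jacobi field $u$ on $\operatorname{reg}\mathbf C$ satisfies*
$$\int_{\mathbf C\cap B_\lambda}u\ge c\lambda^{n-\alpha}\int_{\mathbf C\cap B_3}u\qquad(0<\lambda\le1).$$
*For a quadratic cylinder one can take $\alpha=2$. For any other cone with an $(n-7)$-dimensional spine one can take $\alpha>2$.*

Estimates of this kind go back to Simon; see [W, CMSW].

*Proof.* Suppose $0<\alpha<\frac{n-2}2$ and $\lambda_1(\mathbf C)<-\alpha(n-2-\alpha)$. Choose a smooth relatively compact domain in the regular part of the link whose first Dirichlet eigenvalue is at most $-\alpha(n-2-\alpha)$. Let $\phi\ge0$ be its first eigenfunction, and put $f(R)=\int u(R\,\cdot)\phi$. The boundary term in Green's formula has a sign, and gives
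$$R^2f''+(n-1)Rf'+\alpha(n-2-\alpha)f\le0.$$
Thus $R^\alpha f$ is a positive concave function of the variable $R^{-(n-2-2\alpha)}\in(0,\infty)$. It is therefore nonincreasing in $R$, and $f(R)\ge R^{-\alpha}f(1)$ for $R\le1$. By (P4), $f(1)\ge c\int_{B_3}u$. Integration in $R$ proves the estimate. By (P5), some $\alpha>1$ is admissible.

Next let $\mathbf C=\mathbf C_0\times\mathbb R^k$, where $k=n-7$ and $\mathbf C_0\subset\mathbb R^8$ is not quadratic. By (P5), $\lambda_1(\mathbf C_0)=-a(5-a)$ for some $a\in(2,\frac52]$. If $\phi_1$ is the first eigenfunction on the link of $\mathbf C_0$, then $\varphi(z,y)=|z|^{-a}\phi_1(z/|z|)$ is a positive homogeneous Jacobi field on $\mathbf C$. For a cutoff $\chi$ on the regular part of the link of $\mathbf C$,
$$\int|\nabla(\chi\varphi)|^2-|\mathrm{II}|^2\chi^2\varphi^2=-a(n-2-a)\int\chi^2\varphi^2+\int\varphi^2|\nabla\chi|^2 .$$
Since $2a\le5$, logarithmic cutoffs in $|z|$ make the last term tend to zero. Hence $\lambda_1(\mathbf C)\le-a(n-2-a)$, and every $\alpha\in(2,a)$ is admissible.

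Finally, let $\mathbf C_0$ be quadratic. Let $\bar u(\rho,y)$ be the mean of $u$ over $\{|z|=\rho\}\times\{y\}$. Then $h=\rho^2\bar u$ satisfies
$$h_{\rho\rho}+\tfrac2\rho h_\rho+\Delta_yh=0.$$
So $h$ is a positive harmonic function on $(\mathbb R^3\setminus0)\times\mathbb R^k$. It extends superharmonically across the polar set $\{0\}\times\mathbb R^k$. The mean value inequality gives $\inf_{B_1}h\ge c\int_{B_3}h$. Since $\int_{\mathbf C\cap B_\lambda}u$ is a constant multiple of $\int_{B_\lambda}\rho^2h$, the estimate holds with exponent $k+5=n-2$. ∎

### 5.2. A barrier for the quadratic cones

For $\mathbf Q=\mathbf Q_{p,q}$ and $z=(z',z'')\in\mathbb R^8$, set
$$\rho=|z|,\qquad a=q|z'|^2,\qquad b=p|z''|^2,\qquad \tau(z)=(a-b)\max\{a,b\}^{2/3}.$$
The function $\tau$ is $C^1$, smooth off $\mathbf Q$, and homogeneous of degree $10/3$. It satisfies
$$|\nabla\tau|\asymp\rho^{7/3},\qquad|\tau|\asymp\rho^{7/3}\operatorname{dist}(z,\mathbf Q),\qquad|D^2\tau|\le C\rho^{4/3}. \tag{5.2}$$

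Write $\mathsf M(G)=|\nabla G|^2\Delta G-D^2G(\nabla G,\nabla G)$. The level sets of $G$ have mean curvature $\mathsf M(G)/|\nabla G|^3$. For a function of $(a,b)$,
$$\frac{\mathsf M(G)}{8pq}=(qaG_a^2+pbG_b^2)(G_a+G_b)+bG_b^2(G_a+2aG_{aa})+aG_a^2(G_b+2bG_{bb})-4abG_aG_bG_{ab}.$$
At $a=1$ and $b=1-x$, with $0<x\le1$, we have
$$\tau=x,\quad\tau_a=1+\tfrac23x,\quad\tau_b=-1,\quad\tau_{aa}=\tfrac43-\tfrac29x,\quad\tau_{ab}=-\tfrac23,\quad\tau_{bb}=0.$$
Using $p+q=6$, we obtain
$$\frac{\mathsf M(\tau)}{8pq}=x\Big(\frac19+\frac29(4q-3p+5)x+\frac{8q}{27}x^2\Big).$$
All coefficients are positive for $(p,q)=(3,3),(2,4),(4,2)$. Exchanging $p$ and $q$ covers the side $\tau<0$. By homogeneity,
$$\mathsf M(|\tau|)\ge c|\tau|\rho^{8/3}\qquad\text{off }\mathbf Q. \tag{5.3}$$
We also regard $\tau$ as a function of $(z,y)\in\mathbb R^8\times\mathbb R^k$, where $k=n-7$.

### 5.3. Cells and weights

Let $\mathcal S=\{(x,t):x\in\operatorname{sing}\Sigma_t\}$. Call $\theta>1$ *exceptional* if $n\ge10$ and $\theta$ is the density of $\mathbf Q_{3,3}$ or $\mathbf Q_{2,4}$. An exceptional $\theta$ determines $\mathbf Q$ and $\tau$.

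A *$(\theta,\eta)$-cell* is a triple $\mathfrak c=(A,x,r)$ with $A\subset\mathcal S$ and $0<r\le\eta^2$, such that $(x,t)\in A$ for some $t$. We require that every $(x',t')\in A$ satisfies:

* $\operatorname{dist}(x,x')\le r$;
* the density ratios of $\Sigma_{t'}$ at $x'$ lie in $[\theta-\eta,\theta+\eta]$ at all radii at most $r/\eta$;
* if $\theta$ is exceptional, the density of $\Sigma_{t'}$ at $x'$ is exactly $\theta$.

Let $T(A)$ be the projection of $A$ to $T$. The *leaves* of the cell are the $\Sigma_t$ with $t\in T(A)$. Define its *separation*
$$\Phi(\mathfrak c)=\inf_{t\ne t'\in T(A)}\frac{|(E_t\triangle E_{t'})\cap B_{2r}(x)|}{|t-t'|}.$$
By (5.1) at radius $r$, we have $\Phi(\mathfrak c)\in(0,\infty]$.

Define the *flatness* by $\mathcal E(\mathfrak c)=1$ if $\theta$ is not exceptional. Otherwise set
$$\mathcal E(\mathfrak c)=r^{1/4}+\min\Big\{1,\ \inf_\iota\,\sup\big\{|\tau(X)|:X\in B_{10},\ \exp_x(r\iota X)\text{ lies on a leaf}\big\}\Big\},$$
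where $\iota$ ranges over linear isometries $\mathbb R^8\times\mathbb R^k\to T_xM$. The *weight* of the cell is
$$\operatorname{wt}(\mathfrak c)=r^{d+n+1}\,\mathcal E(\mathfrak c)/\Phi(\mathfrak c)<\infty .$$

We have
$$r^d\operatorname{diam}T(A)\le C\operatorname{wt}(\mathfrak c). \tag{5.4}$$
To see this, it suffices to show that $|(E_t\triangle E_{t'})\cap B_{2r}(x)|\le Cr^{n+1}\mathcal E$ for $t,t'\in T(A)$. This is trivial unless $\mathcal E$ is small. In that case, in a suitable frame, the leaves miss the two connected sets $B_{10}\cap\{\pm\tau>\mathcal E\}$. By (5.2), the rest of $B_{10}$ has volume at most $C\mathcal E$. By the density bounds, each $E_t$ contains exactly one of the two sets. By nesting, it is the same one for all $t\in T(A)$. This proves (5.4).

**Lemma 5.3.** *For each $\theta>1$ there is $\eta>0$ with the following property. Every $(\theta,\eta)$-cell $\mathfrak c=(A,x,r)$ admits finitely many $(\theta,\eta)$-cells $\mathfrak c_i=(A_i,x_i,r_i)$ such that*
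$$A=\bigcup_iA_i,\qquad r_i\le r/2,\qquad\sum_i\operatorname{wt}(\mathfrak c_i)\le\tfrac12\operatorname{wt}(\mathfrak c).$$

*Proof of Theorem 5.1, assuming Lemma 5.3.* Countably many intervals $(\theta-\eta(\theta),\theta+\eta(\theta))$ with nonexceptional centers cover all nonexceptional densities. There are at most two exceptional densities. Since density ratios converge at each point, $\mathcal S$ is covered by countably many cells to which the lemma applies.

Fix one such cell $(A,x,r)$ and apply the lemma $i$ times. Let $G_i(t)$ be the sum of $(r')^d$ over the resulting cells $(A',x',r')$ for which $t$ lies in the convex hull of $T(A')$. By (5.4), $\int G_i\,dt\le C2^{-i}$. Hence $G_i(t)\to0$ for almost every $t$. Finally,
$$\mathcal H^d_\infty\{x':(x',t)\in A\}\le CG_i(t),$$
and a set of zero content has zero Hausdorff measure. ∎

### 5.4. Proof of Lemma 5.3

Suppose the lemma fails for $(\theta,1/j)$-cells $\mathfrak c_j=(A_j,x_j,r_j)$. Their weights are positive: a cell of weight zero has only one value of $t$, and any subdivision works. Rescale normal coordinates at $x_j$ by $r_j^{-1}$. The metrics are then within $O(r_j^2)$ of the Euclidean metric, and the mean curvature is $O(r_j)$.

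**Step 1: all leaves converge to one cone.** The set corresponding to the center converges to a minimizing cone $\mathbf E$. Its boundary $\mathbf C$ has density $\theta$ and is therefore nonflat.

Take any $(X_j,t_j)\in A_j$ with $X_j\to X$. Every limit of $E_{t_j}$ has the form $X+\mathbf E'$, where $\mathbf E'$ is a minimizing cone. This limit is nested with $\mathbf E$. Blowing down and using (P4) gives $\mathbf E'=\mathbf E$.

By scaling, $\mathbf E$ and $aX+\mathbf E$ are nested in the same order for every $a>0$. So the bounded Jacobi field $X\cdot\nu$ has a sign. By Lemma 5.2 and the strong maximum principle, it vanishes. Thus $X$ lies in the spine of $\mathbf C$, and $E_{t_j}\to\mathbf E$.

**Step 2: subdivision.** Let $\ell$ be the dimension of the spine, and let $\alpha$ be given by Lemma 5.2. Fix $\lambda\in(0,\frac1{100})$, to be chosen later. All constants below are independent of $\lambda$.

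Choose a maximal $\lambda r_j$-separated set $\{x_{ij}\}_i$ among the points of $A_j$. Let $\mathfrak c_{ij}$ be the cell with center $x_{ij}$ and radius $\lambda r_j$ consisting of the elements of $A_j$ within that distance of $x_{ij}$. Along a subsequence, the number of these cells is constant and the rescaled centers converge to $\lambda$-separated points $X_i$ of the spine. There are at most $C\lambda^{-\ell}$ of them.

For any choice of distinct $t_j,t_j'\in T(A_j)$, Corollary 3.2(a) and Lemma 5.2, centered at $X_i$, give
$$\liminf_j\frac{|(E_{t_j}\triangle E_{t_j'})\cap B_{2\lambda r_j}(x_{ij})|}{|(E_{t_j}\triangle E_{t_j'})\cap B_{2r_j}(x_j)|}\ge c\lambda^{n-\alpha}.$$
Hence $\Phi(\mathfrak c_{ij})\ge c\lambda^{n-\alpha}\Phi(\mathfrak c_j)$ for large $j$. Writing $\epsilon_j=\mathcal E(\mathfrak c_j)$, we obtain
$$\sum_i\frac{\operatorname{wt}(\mathfrak c_{ij})}{\operatorname{wt}(\mathfrak c_j)}\le C\lambda^{d+1+\alpha}\sum_i\frac{\mathcal E(\mathfrak c_{ij})}{\epsilon_j}. \tag{5.5}$$

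Suppose first that $\inf_j\epsilon_j>0$. If $n\ge10$, then $\mathbf C$ is not a quadratic cylinder, since otherwise Step 1 would give $\epsilon_j\to0$. Thus either $\ell\le d+2$ and $\alpha>1$, or $\ell=n-7=d+3$ and $\alpha>2$. The right side of (5.5) is at most $C\lambda^{d+1+\alpha-\ell}$. This is less than $\frac12$ for small $\lambda$, a contradiction.

We may therefore assume $\epsilon_j\to0$. Then $\theta$ is exceptional and $k=d+3$. Choose frames in which all leaves satisfy $|\tau|\le\epsilon_j$ in $B_{10}$. In these frames $\mathbf C=\mathbf Q\times\mathbb R^k$, and we take $\alpha=2$. Orient $\mathbf C$ by $\nu=\nabla\tau/|\nabla\tau|$. Note that $r_j\le\epsilon_j^4$.

**Step 3: limiting Jacobi fields.** For $(X_j,t_j)\in A_j$, let $\psi_j$ be the graph function of $\Sigma_{t_j}$ over an exhaustion of $\operatorname{reg}\mathbf C\cap B_{10}$. Along a subsequence, $X_j\to(0,y)$ and $\psi_j/\epsilon_j\to u$, where
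$$Lu=0,\qquad|u|\le C\rho^{-7/3}.$$
Let $\mathcal K$ be the set of all such limits $(u,y)$, with the topology of locally uniform convergence. By Arzelà–Ascoli and compactness for Hausdorff convergence of sets, we may assume that $\mathcal K$ is compact and that each element is a limit along the whole sequence. Since the leaves are nested, *any two of the functions $u$ are ordered*.

The Laplace eigenvalues on the link of $\mathbf Q$ are
$$\tfrac6p\,i(i+p-1)+\tfrac6q\,i'(i'+q-1),\qquad i,i'\ge0.$$
The first three are $0,6,12$. Their eigenfunctions are the constants, the normal components of translations, and the normal components of rotations. All other eigenvalues are at least $15$. Also $|\mathrm{II}|^2=6/\rho^2$. Decompose accordingly:
$$u=\rho^{-2}h(\rho,y)+\xi(\rho,y)\cdot\nu+\big(R(\rho,y)z\big)\cdot\nu+u^\perp. \tag{5.6}$$
Here $\xi$ takes values in $\mathbb R^8$, and $R$ takes values in the skew matrices that are off-diagonal for the splitting $z=(z',z'')$.

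Separation of variables shows that $h$, $\xi$ and $R$ are harmonic off the axis in $\mathbb R^m\times\mathbb R^k$, for $m=3,7,9$ respectively, when $\rho$ is read as the radius in $\mathbb R^m$. They are bounded by $C\rho^{-1/3}$, $C\rho^{-7/3}$ and $C\rho^{-10/3}$. Each bound is $o(\rho^{2-m})$, so the singularities are removable. Thus these functions are smooth and radial in $\mathbb R^m$, with uniform derivative bounds on $B_9$.

Where it is positive, the function $v(\rho,y)=\|u^\perp(\rho\,\cdot,y)\|_{L^2(\text{link})}$ is a subsolution of
$$\partial_\rho^2+\tfrac6\rho\partial_\rho+\Delta_y-9\rho^{-2}.$$
This operator sends $\rho^{4/3}$ to $-\frac59\rho^{-2/3}$, and sends $\rho^{-3}$ to a negative function. It sends $|y-y_0|^4\rho^{-7/3}$ to a function bounded above by $C\rho^{-1/3}$. For a large constant $C_1$ and every $\eta'>0$, the maximum principle on $\{\rho\le1,\ |y-y_0|\le1\}$ therefore gives
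$$v\le C\big(C_1\rho^{4/3}+|y-y_0|^4\rho^{-7/3}\big)+\eta'\rho^{-3}.$$
Let $\eta'\to0$, put $y=y_0$, and apply interior estimates at scale $\rho$. We obtain
$$|u^\perp|\le C\rho^{4/3},\qquad|u|\le C\rho^{-2}\qquad(\rho\le\tfrac12,\ |y|\le5). \tag{5.7}$$

**Step 4: convergence up to the spine.** Suppose $\psi_j/\epsilon_j\to u$. We claim that
$$Z_j\in\Sigma_{t_j},\ \ Z_j\to Z\in B_3\quad\Longrightarrow\quad\tau(Z_j)/\epsilon_j\to(|\nabla\tau|\,u)(Z), \tag{5.8}$$
where the right side is defined to be zero on the spine. Off the spine this follows from graphical convergence.

Fix a small $\rho_0>0$. For $|y_0|\le3$, put $f(y)=\rho_0^{1/3}+|y-y_0|^2$. Let $\beta$ be the maximum of $|\tau|/f$ on
$$\Sigma_{t_j}\cap\{\rho\le\rho_0,\ |y-y_0|\le1\}.$$
For large $j$, we have $|\tau|/f\le C_0\epsilon_j$ on the boundary of this region, with $C_0\ge1$ independent of $\rho_0$. This follows from (5.7) where $\rho=\rho_0$, and from $|\tau|\le\epsilon_j$ where $|y-y_0|=1$.

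Suppose $\beta>C_0\epsilon_j$. Then the leaf touches the smooth hypersurface $\{|\tau|=\beta f\}$ at an interior point, from the side $\{|\tau|\le\beta f\}$. The touching point is regular by (P1). At that point,
$$\beta|Df|\le\rho_0^{5/6}|\tau|/\rho,\qquad\beta|D^2f|\le C\rho_0^{5/3}|\tau|/\rho^2.$$
By (5.2) and (5.3),
$$\mathsf M(|\tau|-\beta f)\ge(c-C\rho_0^{5/3})|\tau|\rho^{8/3}.$$
For small $\rho_0$, the Euclidean mean curvature of the barrier is therefore at least $c|\tau|\rho^{-13/3}\ge c\epsilon_j\rho_0^{1/3}/\rho$. Its second fundamental form is $O(1/\rho)$, so passing to the actual metric changes its mean curvature by $O(r_j/\rho)$. The leaf has mean curvature $O(r_j)$. Since $r_j=o(\epsilon_j)$, this contradicts the comparison of mean curvatures at the touching point.

Thus $|\tau|\le C_0\epsilon_j\rho_0^{1/3}$ on $\Sigma_{t_j}\cap\{\rho\le\rho_0,\ |y|\le3\}$ for large $j$. This proves (5.8).

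**Step 5: vanishing at the singular point.** Suppose also that $X_j=(z_j,y_j)\to(0,y)$. We claim that
$$h\text{ and its derivatives of order at most }2\text{ vanish at }(0,y),\qquad z_j/\epsilon_j\to\xi(0,y). \tag{5.9}$$

Put $e_j=\epsilon_j+|z_j|$. Along a subsequence, $\epsilon_j/e_j\to\gamma$ and $z_j/e_j\to\hat z$, where $\gamma+|\hat z|=1$. Recenter the normal coordinates at $X_j$. Up to an error $O(r_j^2)$, this is a translation. The recentered leaf $\Sigma_j$ satisfies $|\tau|\le Ce_j$ in $B_2$. Its graph function $\tilde\psi_j$ satisfies
$$\tilde\psi_j/e_j\to \tilde u:=\gamma\,u(\cdot+(0,y))-\hat z\cdot\nu .$$

We first bound the area of $\Sigma_j\cap B_1$. Let $C_2$ be a large constant. Covering by balls of radius $C_2e_j^{3/10}$ shows that the part where $\rho\le C_2e_j^{3/10}$ has area at most $Ce_j^{21/10}$.

On the remaining part, (5.2) gives $\operatorname{dist}(\cdot,\mathbf C)\le CC_2^{-10/3}\rho$. By (P1) and interior estimates, the leaf is a single graph there, with
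$$|\tilde\psi_j|/\rho+|\nabla\tilde\psi_j|\le Ce_j\rho^{-10/3}.$$
Since $\mathbf C$ is minimal, the Euclidean area element of this graph is at most $1+Ce_j^2\rho^{-20/3}$. The function $\rho^{-20/3}$ is locally integrable on $\mathbf C$, because $20/3<7$. Moreover $|X+\tilde\psi_j\nu|\ge|X|$, so the part of the graph in $B_1$ lies over $\mathbf C\cap B_1$. Hence
$$\mathcal H^n(\Sigma_j\cap B_1)\le\omega_n\theta+Ce_j^2.$$

The density of $\Sigma_j$ at the origin is exactly $\theta$. The monotonicity formula, whose error is $O(r_j)$, now gives
$$\int_{\Sigma_j\cap B_1}\frac{(X\cdot\nu_j)^2}{|X|^{n+2}}\le Ce_j^2.$$
Divide by $e_j^2$ and pass to the limit on compact subsets of $\operatorname{reg}\mathbf C$:
$$\int_{\mathbf C\cap B_1}\frac{(X\cdot\nabla \tilde u-\tilde u)^2}{|X|^{n+2}}<\infty .$$

By orthogonality on the link of $\mathbf Q$, the same holds for each component of $\tilde u$ in the decomposition (5.6). A nonzero leading term of homogeneity less than $1$ would make the integral diverge. In the first component, this forces the Taylor terms of $\gamma h$ of degree at most $2$ to vanish. In the second, it forces $\gamma\xi(0,y)=\hat z$. Since $\gamma+|\hat z|=1$, we have $\gamma>0$. The argument applies to every subsequence, so (5.9) follows.

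**Step 6: the cubic term vanishes almost everywhere.** For $(u,y)\in\mathcal K$, put $\Gamma(u,y)=|D^3h(0,y)|$. This is a bounded continuous function on $\mathcal K$. We claim that, for each $\kappa>0$, the compact set
$$Y_\kappa=\{y:\ \Gamma(u,y)\ge\kappa\text{ for some }(u,y)\in\mathcal K\}\subset\mathbb R^k$$
has Lebesgue measure zero.

For $(u,y),(u',y')\in\mathcal K$, the harmonic function $h-h'$ has a sign, and $h'(0,y')=0$. Harnack's inequality gives
$$\|h-h'\|_{C^2(B_3)}\le C|h(0,y')|\le C\big(\Gamma(u,y)|y'-y|^3+|y'-y|^4\big). \tag{5.10}$$
Since $D^2h'(0,y')=0$, it follows that $|D^2h(0,y')|\le C|y'-y|^3$.

Suppose $y$ is a density point of $Y_\kappa$, and choose $(u,y)\in\mathcal K$ with $\Gamma(u,y)\ge\kappa$. Points $y'\in Y_\kappa$ approach $y$ from every direction $e\in\mathbb R^k$. Hence $\partial_eD^2h(0,y)=0$ for all such $e$. The cubic Taylor term of $h$ then depends only on the $\mathbb R^3$ variable. It is also radial in that variable, so it vanishes. This contradicts $\Gamma(u,y)\ge\kappa$ and proves the claim.

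**Step 7: improvement of flatness.** Consider one of the cells $\mathfrak c_{ij}$. Along a subsequence, its center and the corresponding leaf converge to some $(u,y)\in\mathcal K$. We claim that
$$\limsup_j\mathcal E(\mathfrak c_{ij})/\epsilon_j\le C\big(\Gamma(u,y)+\lambda^{1/4}\big). \tag{5.11}$$

The map
$$V(z,\tilde y)=\xi(0,y)+D_y\xi(0,y)(\tilde y-y)+R(0,y)z$$
is the $\mathbb R^8$-component of a Euclidean Killing field. Move the origin to the center of $\mathfrak c_{ij}$. Rotate the frame by the exponential of $\epsilon_j$ times the linear part of this Killing field. By (5.9), the new $z$-coordinate is
$$z^{\rm new}=z-\epsilon_jV+o(\epsilon_j)\qquad\text{uniformly on }B_3.$$

By (5.6), (5.7) and (5.9), on $\mathbf C\cap B_{20\lambda}(0,y)$ we have
$$\rho^{7/3}|u-V\cdot\nu|\le C\lambda^{10/3}\big(\Gamma(u,y)+\lambda^{1/3}\big). \tag{5.12}$$

Any other sequence of leaves of $\mathfrak c_{ij}$ subconverges to some $(u',y')\in\mathcal K$ with $|y'-y|\le\lambda$. The Jacobi field $u'-u$ has a sign. By Harnack's inequality at scale $\rho$, its size is controlled by its mean over the link. Thus (5.10) gives
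$$|u'-u|\le C\rho^{-2}|h'-h|\le C\rho^{-2}\big(\Gamma(u,y)\lambda^3+\lambda^4\big).$$
So (5.12) also holds with $u'$ in place of $u$ on the left side.

Since $\tau$ is $C^1$, (5.8) shows that along these leaves $\tau(z^{\rm new})/\epsilon_j$ converges uniformly to $|\nabla\tau|(u'-V\cdot\nu)$. Rescaling to the radius of $\mathfrak c_{ij}$ divides $\tau$ by $\lambda^{10/3}$. Finally, $(\lambda r_j)^{1/4}\le\lambda^{1/4}\epsilon_j$. This proves (5.11).

**Conclusion.** There are at most $C\lambda^{-k}$ limiting centers. At most $C\lambda^{-k}|N_\lambda(Y_\kappa)|$ of them lie in $Y_\kappa$, where the neighborhood and its measure are taken in $\mathbb R^k$. Since $d+1+\alpha=k$, (5.5) and (5.11) give
$$\limsup_j\sum_i\frac{\operatorname{wt}(\mathfrak c_{ij})}{\operatorname{wt}(\mathfrak c_j)}\le C\big(\kappa+\lambda^{1/4}+|N_\lambda(Y_\kappa)|\big).$$
Choose first $\kappa$ and then $\lambda$ small. By Step 6, the right side is less than $\frac12$. This contradiction proves Lemma 5.3, and hence Theorem 5.1. ∎

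## 6. Perturbing the metric

**Theorem 6.1.** *Suppose the minimizer $E\in\mathcal I_s(g)$ is unique. There is a smooth family of conformal metrics $g_p$, $p\in\mathbb R^{N+1}$, with $g_0=g$ and the following property. For almost every sufficiently small $p$, every $E'\in\mathcal I_s(g_p)$ satisfies $\mathcal H^d(\operatorname{sing}\partial E')=0$.*

Let $\Sigma=\partial E$ and $S=\operatorname{sing}\Sigma$. If $S=\emptyset$, the theorem follows from (P1) and (P2). Assume $S\ne\emptyset$.

### 6.1. The family

Take $U_0$ from Proposition 4.1. Choose a relatively open neighborhood $V$ of $S$ in $\Sigma$ such that $\overline V\subset U_0$ and $W=\Sigma\setminus V$ is a compact smooth manifold with boundary.

Since $\mathcal H^{n-1}(S)=0$, every component of $\operatorname{reg}\Sigma$ defines a varifold in $M$ with mean curvature bounded by $\Lambda$. By monotonicity, the areas of these components have a positive lower bound. We take $V$ of smaller area, so that it contains no entire component.

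Let $W_a$ be the closed intrinsic $a$-neighborhood of $W$ in $\operatorname{reg}\Sigma$. Fix $a_0>0$ such that $W_{3a_0}\setminus W$ is a smooth collar of $\partial W$. A smooth function $\zeta:\operatorname{reg}\Sigma\to[0,1]$ is *admissible* if $\zeta=0$ near $W$ and $\zeta=1$ outside $W_{a_0}$.

Choose linearly independent functions $f_1,f_2,\ldots\in C_c^\infty(\operatorname{int}W)$ with dense span in $L^2(W)$ and with $\int f_1\ne0$. Put $X_N=\operatorname{span}\{f_1,\dots,f_N\}$. Choose $\varphi_i\in C^\infty(M)$, vanishing near $\overline V$, such that
$$\varphi_i=0,\qquad n\,\partial_\nu\varphi_i=f_i\qquad\text{on }\Sigma.$$
Also choose a nonzero function $\varphi_0\ge0$ in $C_c^\infty(E)$. For an integer $N$ to be fixed below, define
$$g_p=\exp\Big(2\sum_{i=0}^Np_i\varphi_i\Big)g.$$
These metrics equal $g$ on a neighborhood $U_1\subset U_0$ of $\overline V$. For $i\ge1$, the derivative of the mean curvature of $\Sigma$ with respect to $p_i$ at $p=0$ is $f_i$.

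Consider the compact space
$$\mathcal M_\epsilon=\{(p,E'):\ |p|\le\epsilon,\ E'\in\mathcal I_s(g_p),\ |E'\triangle E|\le\epsilon\}.$$
For small $\epsilon$, each $\partial E'$ is a graph $\psi'$ over $W_{3a_0}$. Let $H'$ be its mean curvature. Define a continuous map $\Psi:\mathcal M_\epsilon\to\mathbb R^{N+1}$ and a nonzero vector $\mathbf b$ by
$$\Psi(p,E')=\Big(\int f_1\psi',\dots,\int f_N\psi',\,H'\Big),\qquad\mathbf b=\Big(\int f_1,\dots,\int f_N,\,0\Big).$$

### 6.2. Linearization

**Lemma 6.2.** *Fix $N$. Let $(p_j',E_j'),(p_j'',E_j'')\in\mathcal M_{1/j}$, and put*
$$w_j=\psi_j''-\psi_j',\qquad D_j=|p_j''-p_j'|+|E_j''\triangle E_j'|.$$
*Suppose $\delta_j>0$, $D_j=O(\delta_j)$ and $H_j''-H_j'=o(\delta_j)$. Then $w_j/\delta_j$ subconverges in $C^2_{\rm loc}(\operatorname{reg}\Sigma)$ to a function $u$ satisfying*
$$Lu\in X_N,\qquad\int\zeta|u|\le\|u\nabla\zeta\|_{L^2}\quad\text{for every admissible }\zeta. \tag{6.1}$$
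*If $u\equiv0$, then $D_j=o(\delta_j)$ along this subsequence.*

*Proof.* We may assume $(p_j''-p_j')/\delta_j\to\dot p$. The functions $w_j/\delta_j$ are bounded in $L^1_{\rm loc}$. Subtracting the mean curvature equations and using interior estimates gives convergence, with $Lu=\sum_{i\ge1}\dot p_if_i$.

Exchange the two minimizers near $S$. More precisely, let $G_j'$ equal $E_j''$ near $S$, and elsewhere let it be bounded by the graph of $\psi_j'+\zeta w_j$. Let $G_j''$ equal $E_j'$ near $S$, and elsewhere let it be bounded by the graph of $\psi_j''-\zeta w_j$. For large $j$, both $G_j'\triangle E_j'$ and $G_j''\triangle E_j''$ are compactly contained in $U_1$, where the metrics equal $g$.

Apply Proposition 4.1 to both competitors and add. The contributions near $S$ cancel, apart from the difference of the mean curvatures. With $v_j=|G_j''\triangle E_j''|$, we get
$$v_j^2\le\mathcal R_\zeta(\psi_j',w_j)+|H_j''-H_j'|\,v_j,$$
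where the splicing error is computed for $\mathcal A_{H_j'}$. By (2.2),
$$\delta_j^{-2}\mathcal R_\zeta(\psi_j',w_j)\to-\mathcal Q(\zeta u,(1-\zeta)u)=\int u^2|\nabla\zeta|^2-\mathcal Q\big(u,\zeta(1-\zeta)u\big).$$
The last term vanishes, because $Lu=0$ outside $W$. Hence $\limsup v_j/\delta_j\le\|u\nabla\zeta\|_{L^2}$. Fatou's lemma gives (6.1).

If $u\equiv0$, then $v_j=o(\delta_j)$, and so $|E_j'\triangle E_j''|=o(\delta_j)$. Also $\dot p_i=0$ for $i\ge1$. Subtracting the two volume constraints $\int(\chi_{E'}-s)\,dV_{g_p}=0$ then gives
$$(n+1)(1-s)\,\dot p_0\int\varphi_0=0.$$
Thus $\dot p=0$. ∎

**Lemma 6.3.** *There is $a_1\in(0,a_0)$ such that the following holds for all large $N$. Suppose $u$ satisfies (6.1) and, for some constant $t$,*
$$\int f_i(u-t)=0\qquad(1\le i\le N).$$
*If $t=0$, then $u\equiv0$. If $t=1$, then $u>\frac12$ on $\partial W_{a_1}$.*

*Proof.* All constants in this proof are independent of $N$. Let $\chi$ be a cutoff supported in $W_{2a_0}$ and equal to $1$ on $W_{a_0}$. Since $Lu\in X_N$, the moment conditions give $\mathcal Q(u,\chi^2(u-t))=0$. Hence
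$$\|u\|_{H^1(W_{a_0})}\le C\big(\|u\|_{L^2(W_{2a_0})}+|t|\big).$$
By (6.1), $\|u\|_{L^1(\Sigma)}\le C\|u\|_{L^2(W_{a_0})}$. Interior estimates for $Lu=0$ then bound $u$ on $W_{2a_0}\setminus W_{a_0}$. Therefore
$$\|u\|_{H^1(W_{a_0})}\le C\big(\|u\|_{L^2(W_{a_0})}+|t|\big). \tag{6.2}$$

We claim that $\|u\|_{L^2(W_{a_0})}\le C|t|$ for all large $N$. Otherwise there are solutions $u_j$ with $N_j\to\infty$, $t_j\to0$ and $\|u_j\|_{L^2(W_{a_0})}=1$. By (6.2), they subconverge weakly in $H^1(W_{a_0})$ and strongly in $L^2$ to some $u\ne0$. The moment conditions give $u=0$ on $W$.

Take admissible cutoffs $\zeta_a$ equal to $1$ outside $W_a$, with $|\nabla\zeta_a|\le C/a$. Passing to the limit in (6.1) and using the one-dimensional Poincaré inequality in the collar, we find
$$\int_{W_{a_0}}\zeta_a|u|\le\|u\nabla\zeta_a\|_{L^2}\le C\|\nabla u\|_{L^2(W_a\setminus W)}.$$
The right side tends to zero as $a\to0$. So $u=0$, a contradiction. This proves the claim.

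If $t=0$, the claim gives $u=0$ on $W_{a_0}$. Then (6.1) gives $u\equiv0$.

If $t=1$, the solutions are uniformly bounded in $H^1(W_{a_0})$. Every weak limit as $N\to\infty$ equals $1$ on $W$ and solves $Lu=0$ in the collar. Boundary estimates give $|u-1|\le C\operatorname{dist}(\cdot,W)$ on $W_{a_0/2}$, uniformly over all such limits. Choose $a_1<a_0/2$ with $Ca_1<\frac14$. The convergence is uniform on $\partial W_{a_1}$ by interior estimates. This proves the last assertion for large $N$. ∎

### 6.3. Nested lines of minimizers

Fix such an $N$. Choose an open set $U\Subset U_1$ with $U\cap\Sigma=\Sigma\setminus W_{a_1}$, whose boundary near $\Sigma$ is the normal cylinder over $\partial W_{a_1}$. Let $K\subset U$ be a compact neighborhood of $S$. For small $\epsilon$, it contains the singular sets of all elements of $\mathcal M_\epsilon$. Take $r_0<\operatorname{dist}(K,\partial U)$ as in Corollary 3.2, with $\Lambda$ from (2.1).

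**Lemma 6.4.** *There are $\epsilon,c,C>0$ such that the following statements hold for $(p',E'),(p'',E'')\in\mathcal M_\epsilon$, with images $\Psi',\Psi''$.*

*(a) $|p''-p'|+|E''\triangle E'|\le C|\Psi''-\Psi'|$.*

*(b) If $\Psi''-\Psi'=t\mathbf b$ with $t>0$, then $E'\cap U\subset E''$, and*
$$|(E''\setminus E')\cap B_{r_0}(x)|\ge ct\qquad\text{for all }x\in K.$$

*Proof.* (a) Otherwise there are pairs in $\mathcal M_{1/j}$ with $D_j>0$ and $|\Psi_j''-\Psi_j'|=o(D_j)$. Apply Lemma 6.2 with $\delta_j=D_j$. The limit $u$ has zero moments, so $u\equiv0$ by Lemma 6.3. Then $D_j=o(D_j)$, which is impossible.

(b) Consider any sequence of such pairs in $\mathcal M_{1/j}$, with parameters $t_j>0$, and any points $x_j\in K$. It suffices to show that, along a subsequence, the inclusion holds and the volume divided by $t_j$ has a positive lower limit.

By (a), Lemma 6.2 applies with $\delta_j=t_j$. Its limit $u$ satisfies the hypotheses of Lemma 6.3 with $t=1$. So $w_j>0$ on $\partial W_{a_1}$ for large $j$. It follows that
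$$Z_j=(E_j'\setminus E_j'')\cap U\Subset U.$$
Apply Proposition 4.1 to the competitors $E_j'\setminus Z_j$ and $E_j''\cup Z_j$. In $U$, these are the intersection and the union of the two minimizers. Since $H_j'=H_j''$, submodularity gives $2|Z_j|^2\le0$. This proves the inclusion.

Consequently $u\ge0$ on $\operatorname{reg}\Sigma\cap U$. By the choice of $V$, every component of this set reaches $\partial W_{a_1}$. The strong maximum principle therefore gives $u>0$ throughout it. If $x_j\to x$, then $x\in K$. Provided $B_{r_0}(x)$ meets $\Sigma$, we obtain
$$\liminf_j t_j^{-1}|(E_j''\setminus E_j')\cap B_{r_0}(x_j)|\ge\int_{\Sigma\cap B_{r_0}(x)}u>0.$$
This proviso is ensured by replacing $K$ with $K\cap\overline{N_{r_0/2}(S)}$. We make this replacement in the statement of the lemma and from now on. The smaller set is still a compact neighborhood of $S$, and Corollary 3.2 holds for it with the same $r_0$. ∎

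*Proof of Theorem 6.1.* Take $\epsilon$ as in Lemma 6.4, and small enough that all singular sets lie in $K$. Let $\mathcal B\subset\mathcal M_\epsilon$ be the set where $\mathcal H^d(\operatorname{sing}\partial E')>0$. By upper semicontinuity of Hausdorff content, $\mathcal B$ is a countable union of compact sets. So is $\Psi(\mathcal B)$.

By Lemma 6.4(a), $\Psi$ is injective. By Lemma 6.4(b), the minimizers whose images lie on any one line parallel to $\mathbf b$ satisfy the hypotheses of Theorem 5.1 in $(U,g)$. Thus $\Psi(\mathcal B)$ meets each such line in a null set. By Fubini's theorem, $\Psi(\mathcal B)$ is null in $\mathbb R^{N+1}$.

By Lemma 6.4(a), the map $\Psi(p,E')\mapsto p$ is Lipschitz from a subset of $\mathbb R^{N+1}$ to $\mathbb R^{N+1}$. Hence the parameters $p$ occurring in $\mathcal B$ form a null set.

Finally, let $p$ be small. By uniqueness and compactness, every $E'\in\mathcal I_s(g_p)$ has $(p,E')\in\mathcal M_\epsilon$, after taking its complement if necessary when $s=\frac12$. This proves the theorem. ∎

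*Proof of Theorem 2.* For each integer $i\ge1$, consider the metrics for which every minimizer satisfies $\mathcal H^d_\infty(\operatorname{sing}\partial E)<1/i$. This set is open by (P1) and (P2). It is dense by (P6) and Theorem 6.1. Intersect these sets with the residual set in (P6). ∎

When $n+1\le11$ we have $d=0$, and the same argument shows that
$$\text{the metrics for which every minimizer is smooth form an open dense set.} \tag{6.3}$$
For $n\le6$ this is automatic.

## 7. Quadratic stability

In this section $n\geq1$ is arbitrary.

**Lemma 7.1.** *Suppose the minimizer $E\in\mathcal I_s(g)$ is unique and (Q) fails. Then there are $(\Lambda+2)$-minimizers $F_j\to E$ such that $\delta_j=|F_j\triangle E|>0$ and*
$$P(F_j)\le P(E)+o(\delta_j^2),\qquad|F_j|-|E|=o(\delta_j^2).$$

*Proof.* By compactness, and after taking complements if necessary when $s=\frac12$, there are sets $G_j$ with
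$$|G_j|=|E|,\qquad 0<\beta_j:=|G_j\triangle E|\to0,\qquad P(G_j)\le P(E)+\beta_j^2/j.$$
Let $F_j$ minimize
$$P(F)+(\Lambda+1)\big||F|-|E|\big|+\big||F\triangle E|-\beta_j\big|.$$
It is a $(\Lambda+2)$-minimizer. Comparison with $G_j$ gives $P(F_j)\le P(E)+\beta_j^2/j$. Together with (2.1), it also gives
$$\big||F_j|-|E|\big|+|\delta_j-\beta_j|\le\beta_j^2/j. \qquad∎$$

**Proposition 7.2.** *Suppose the minimizer $E\in\mathcal I_s(g)$ is unique. There are metrics $g'$ arbitrarily close to $g$ for which $\mathcal I_s(g')=\mathcal I_s(g)$ and (Q) holds.*

*Proof.* Let $\Sigma=\partial E$. Fix an admissible cutoff $\zeta$ as in §6.1. Choose a nonnegative $\phi\in C_c^\infty(\operatorname{reg}\Sigma)$ equal to $1$ on the support of $1-\zeta$. If $\Sigma$ is smooth, take $\zeta=0$ and $\phi=1$.

As in [N1], we use a perturbation that preserves the volume form. In a thin tube over $\operatorname{spt}\phi$, write $g=dt^2+g_t$, where $t$ is the signed distance to $\Sigma$. Let $\chi\geq0$ be a cutoff equal to $1$ near $t=0$. For small $\epsilon>0$, set
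$$g'=e^{-2na}dt^2+e^{2a}g_t,\qquad a=\epsilon\,\phi(x)\chi(t)t^2.$$
Then $dV_{g'}=dV_g$ and $P_{g'}(E)=P_g(E)$. If $|\nabla\psi|\le\frac12$, then
$$e^{2na}+e^{-2a}|\nabla\psi|^2\ge1+|\nabla\psi|^2+a.$$
So, whenever $\partial F$ is a $C^1$-small graph $\psi$ in the tube,
$$P_{g'}(F)\ge P_g(F)+c\epsilon\int\phi\psi^2. \tag{7.1}$$
For small $\epsilon$, this applies to every $F\in\mathcal I_s(g')$, by (P1) and (P2). Such an $F$ has $P_g(F)\le P_{g'}(F)\le P_g(E)$. Hence $\mathcal I_s(g')=\mathcal I_s(g)$.

Fix such an $\epsilon$, and suppose (Q) fails for $g'$. Take $F_j$ from Lemma 7.1 for the metric $g'$, with graph functions $\psi_j$. Let $\mathcal D(F)=\mathcal A_H(F)-\mathcal A_H(E)$, computed in the metric $g$. From (7.1) and (2.1),
$$\int\phi\psi_j^2=o(\delta_j^2),\qquad\mathcal D(F_j)\le o(\delta_j^2). \tag{7.2}$$

Let $G_j$ equal $F_j$ near the singular set, and elsewhere let it be bounded by the graph of $\zeta\psi_j$. Let $\tilde G_j$ be bounded by the graph of $(1-\zeta)\psi_j$. Then
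$$\mathcal D(G_j)+\mathcal D(\tilde G_j)=\mathcal D(F_j)+\mathcal R_\zeta(0,\psi_j).$$
The integrand $\mathcal L$ is uniformly convex in the gradient variable near zero. Taylor's formula therefore gives $\mathcal D(\tilde G_j)\ge-C\int\phi\psi_j^2$. Similarly, (2.2) gives
$$\mathcal R_\zeta(0,\psi_j)\le\int-c\,\zeta(1-\zeta)|\nabla\psi_j|^2+C|\nabla\zeta||\psi_j||\nabla\psi_j|+C\phi\psi_j^2.$$
Since $\zeta$ is smooth with values in $[0,1]$, we have $|\nabla\zeta|^2\le C\zeta(1-\zeta)$. Thus $\mathcal R_\zeta(0,\psi_j)\le C\int\phi\psi_j^2$.

By Proposition 4.1 and (7.2), $|G_j\triangle E|^2\le\mathcal D(G_j)\le o(\delta_j^2)$. Hence
$$\delta_j\le|G_j\triangle E|+C\int\phi|\psi_j|=o(\delta_j),$$
a contradiction. ∎

*Proof of Theorem 3.* Combine Proposition 7.2 with (P6). ∎

*Proof of Theorem 1.* First we note that, for a unique smooth minimizer, (Q) is equivalent to strict stability. Testing (Q) on smooth volume-preserving variations gives $\mathcal Q(u,u)\ge c\|u\|_{L^1}^2$ for smooth $u$ of mean zero. Applying this to the first constrained eigenfunction gives strict stability.

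Conversely, suppose the boundary is strictly stable and (Q) fails. The sets in Lemma 7.1 are graphs with $\psi_j\to0$ in $C^1$ and $\int\psi_j=o(\|\psi_j\|_{L^1})$. Hence
$$\mathcal D(F_j)=\tfrac12\mathcal Q(\psi_j,\psi_j)+o(\|\psi_j\|_{H^1}^2)\ge c\delta_j^2,$$
contradicting that lemma.

*Density.* By (6.3) and (P6), metrics with a unique smooth minimizer are dense. Proposition 7.2 gives nearby metrics with the same minimizer for which (Q), and hence strict stability, holds.

*Openness.* Suppose the minimizer $E\in\mathcal I_s(g)$ is unique, smooth and strictly stable. Let $(g_j,s_j)\to(g,s)$, where we require $s_j=s$ if $s=\frac12$. All minimizers for $(g_j,s_j)$ converge smoothly to $E$, up to complement when $s=\frac12$. They are therefore smooth and strictly stable for large $j$.

Suppose there are two distinct minimizers near $E$ for infinitely many $j$. Normalize their graph difference $w_j$ and their mean curvature difference by $\|w_j\|_{L^2}+|H_j''-H_j'|$. In the limit we obtain a nonzero pair $(u,h)$, with $h$ constant, such that $-Lu=h$ and $\int u=0$. Then $\mathcal Q(u,u)=0$. Strict stability gives $u=0$, and so $h=0$, a contradiction. Thus the minimizer is unique for large $j$, and (Q) follows. ∎

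*Proof of Corollary 4.* We have just shown that the conclusions are open in $(g,s)$ for $s\ne\frac12$. They are also invariant under constant rescaling of the metric.

Given $(g,m)$, rescale $g$ slightly so that $s=m/|M|\ne\frac12$. Apply Theorem 1 at this fraction, and rescale the resulting metric to restore the total volume. This proves density in (1) and (2). For (3), intersect the open dense sets of Theorem 1 over all rational $s\ne\frac12$, and use openness in $s$. ∎

## References

[AFM] E. Acerbi, N. Fusco, M. Morini, *Minimality via second variation for a nonlocal isoperimetric problem*, Comm. Math. Phys. 322 (2013).

[BP] C. Bavard, P. Pansu, *Sur le volume minimal de $\mathbb R^2$*, Ann. Sci. École Norm. Sup. 19 (1986).

[BG] E. Bombieri, E. Giusti, *Harnack's inequality for elliptic differential equations on minimal surfaces*, Invent. Math. 15 (1972).

[CES] O. Chodosh, M. Engelstein, L. Spolaor, *The Riemannian quantitative isoperimetric inequality*, J. Eur. Math. Soc. 25 (2023).

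[CMS1] O. Chodosh, C. Mantoulidis, F. Schulze, *Generic regularity for minimizing hypersurfaces in dimensions 9 and 10*, arXiv:2302.02253.

[CMS2] O. Chodosh, C. Mantoulidis, F. Schulze, *Improved generic regularity of codimension-1 minimizing integral currents*, arXiv:2306.13191.

[CMSW] O. Chodosh, C. Mantoulidis, F. Schulze, Z. Wang, *Generic regularity for minimizing hypersurfaces in dimension 11*, arXiv:2506.12852.

[CL] M. Cicalese, G. P. Leonardi, *A selection principle for the sharp quantitative isoperimetric inequality*, Arch. Ration. Mech. Anal. 206 (2012).

[DM] G. De Philippis, F. Maggi, *Sharp stability inequalities for the Plateau problem*, J. Differential Geom. 96 (2014).

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[HS] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).

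[Liu] Z. Liu, *Stability inequalities for Lawson cones* (2019).

[Mag] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[MN1] K. Marshall-Stevens, G. Niu, *Isoperimetry by stretching*, arXiv:2603.12363.

[MN2] K. Marshall-Stevens, G. Niu, *Isoperimetry of singular CMC hypersurfaces*, arXiv:2610.13423.

[MNP] K. Marshall-Stevens, G. Niu, D. Parise, *Generic regularity of isoperimetric regions in dimension eight*, arXiv:2511.03795.

[Mor] F. Morgan, *Regularity of isoperimetric hypersurfaces in Riemannian manifolds*, Trans. Amer. Math. Soc. 355 (2003).

[N1] G. Niu, *Generic uniqueness of isoperimetric regions in arbitrary dimension*, arXiv:2609.20790.

[N2] G. Niu, *A quantitative inequality for general area-minimizing hypercones*, arXiv:2609.24958.

[Per] O. Perdomo, *First stability eigenvalue characterization of Clifford hypersurfaces*, Proc. Amer. Math. Soc. 130 (2002).

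[Rit] M. Ritoré, *Isoperimetric Inequalities in Riemannian Manifolds*, Birkhäuser, 2023.

[Si1] L. Simon, *A strict maximum principle for area minimizing hypersurfaces*, J. Differential Geom. 26 (1987).

[Si2] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[Sm] N. Smale, *Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds*, Comm. Anal. Geom. 1 (1993).

[So] P. Simões, *A class of minimal cones in $\mathbb R^n$, $n\ge8$, that minimize area*, thesis, University of California, Berkeley.

[Ss] J. Simons, *Minimal varieties in Riemannian manifolds*, Ann. of Math. 88 (1968).

[Sz] G. Székelyhidi, *Uniqueness of certain cylindrical tangent cones*, arXiv:2012.02065.

[W] Z. Wang, *Mean convex smoothing of mean convex cones*, Geom. Funct. Anal. 34 (2024).

[Z] J. J. Zhu, *First stability eigenvalue of singular minimal hypersurfaces in spheres*, Calc. Var. Partial Differential Equations 57 (2018).
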